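\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\g}{{\rm g}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\l}{\lambda}
\newcommand{\demo}{\noindent{\it Proof.} }
\newcommand{\findemo}{\qed\bigskip}

\begin{document}

\title[Spectral clusters and Weyl's law]
{Spectral clusters and the sharp Weyl law\\
for H\"older metrics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal remainder exponent in Weyl's law on a closed surface
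with a metric of class $C^s$, where $\frac12<s<1$. The remainder is
$O(\l+\l^{2-\sigma+\eps})$ with $\sigma=\frac{2s(s+2)}{2s+3}$.
In particular, the remainder and the dimension of a spectral cluster are
$O(\l)$, as for smooth metrics, when $s>\frac{\sqrt7-1}2$. Both bounds can
fail when $s<\frac{\sqrt7-1}2$. The proof rests on controlling the flow of
energy outside a subspace of small dimension.
\end{abstract}

\maketitle

\section{Introduction}
This paper determines how the remainder in Weyl's law, and with it the
number of eigenvalues in a spectral cluster, depends on the H\"older
regularity of the metric. We work in two dimensions. The bounds known for
smooth metrics turn out to persist well below Lipschitz regularity, down to
a threshold which we identify.

Let $(M,\g)$ be a compact surface without boundary, of area $|M|$, and let
$N(\l)$ be the number of eigenvalues of $-\Delta_\g$ not exceeding $\l^2$.
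The {\it spectral clusters} of frequency $\l$ are the linear combinations of
eigenfunctions with frequencies in $(\l-1,\l]$. They form a space of
dimension $N(\l)-N(\l-1)$. For smooth $\g$, Avakumovi\'c \cite{Av} and
H\"ormander \cite{Ho} proved that
\begin{equation}\label{weyl}
N(\l)=\frac{|M|}{4\pi}\,\l^2+O(\l)\,,
\end{equation}
and the sphere shows that the remainder cannot be improved.

The dimension bound $N(\l)-N(\l-1)\lesssim\l$ is the integrated form of the
estimate $\|f\|_{L^\infty}\lesssim\l^{1/2}\|f\|_{L^2}$ for clusters, which is
the endpoint of Sogge's $L^p$ bounds \cite{So}. Smith \cite{Sm} extended this
estimate to Lipschitz metrics, and Koch, Smith and Tataru \cite{KST2,KST3}
treated $6<p<\infty$ by bounding the rate at which energy spreads. For $C^s$
coefficients with $s<1$ there is no such bound on the flow of energy.
Eigenfunctions can be exponentially localized, and the best $L^\infty$ bound
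is $\l^{1-s/2}$; see \cite{KST1}. This gives only $O(\l^{2-s})$ for the
dimension.

Work on Weyl's law has met the same barrier. The sharp remainder was
obtained by Zielinski \cite{Zi2} for $C^{1,1}$ coefficients, by Ivrii
\cite{Iv} for $C^s$ with $s>1$, and by Bronstein and Ivrii \cite{BI} when the
first derivatives have a logarithmic modulus of continuity. For $s\le1$ the
known remainder is $O(\l^{2-s+\eps})$; see Zielinski \cite{Zi1} and Miyazaki
\cite{Mi}. A recent discussion in connection with spectral clusters is given
in \cite{CNS}.

We show that the eigenvalue count is governed by a larger exponent. Let
$$
\sigma(s)=\frac{2s(s+2)}{2s+3}=s+\frac s{2s+3}\,,\qquad
s_*=\frac{\sqrt7-1}2=0.8228\ldots\,,
$$
so that $\sigma(s_*)=1$.

\begin{theorem}\label{upper}
Suppose that $\g$ is of class $C^s$, with $\frac12<s<1$. If $\gamma\le1$ and
$\gamma<\sigma(s)$, then
$$
N(\l)=\frac{|M|}{4\pi}\,\l^2+O(\l^{2-\gamma})\,.
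$$
In particular, \eqref{weyl} holds whenever $s>s_*$.
\end{theorem}

\begin{theorem}\label{lower}
Suppose that $\frac12<s<s_*$. Every closed surface carries a $C^s$ metric for
which the remainder is not $O(\l^{2-\gamma})$ for any $\gamma>\sigma(s)$, and
for which $N(\l)-N(\l-1)$ is not $O(\l)$.
\end{theorem}

We do not decide the endpoint $\gamma=\sigma(s)$, which includes the case
$s=s_*$, nor do we find the optimal exponent for $s\le\frac12$.

The exponent arises as follows. Let $\delta=\l^{-2s/(2s+3)}$. A $C^s$ metric
can contain about $\delta^{-1}$ families of parallel wave guides of width
$(\l\delta)^{-1}$, one family for each direction, since their sum enjoys
square root cancellation. Together they trap a substantial part of all waves
of frequency $\l$. An oscillation of frequency $2\l$ and size
$\l^{-s}\delta^{1/2}=\l^{-\sigma(s)}$ along each guide then reflects these
waves, and moves their frequencies by $\l^{1-\sigma(s)}$. Single guides appear
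in \cite{SmSo,SmTa}, and localization by reflection in \cite{CZ,KST1}. The
combination is an instance of the Peierls instability of a flat Fermi surface,
and the modes we use are the zero modes of Jackiw and Rebbi \cite{JR}. The
point here is to run the construction in nearly all directions at once.

For the upper bound we separate the frequencies of the metric that are small
compared to $\l$ from the rest. For the first part we recover the energy flow
estimate of the Lipschitz case, on a subspace of small codimension. The force
exerted by the metric is controlled in Hilbert--Schmidt norm by a form of
velocity averaging; compare \cite{DL} and, for Wigner functions, \cite{GM}.
This is combined with a multiplier identity as in \cite{PV}, by induction on
scales. A commutator identity, in the spirit of the sum rules of Harrell and
Stubbe \cite{HS}, then yields Weyl's law. The second part of the metric is
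treated as a perturbation. For this we show that most wave packets remain
coherent for much longer than the worst ones do. The idea of averaging a rough
force along trajectories is also found in \cite{CJ}.

Sections \ref{s:force}--\ref{s:trace} treat the low frequency part of the
metric. Section \ref{s:tube} constructs the wave packets, which are used in
Section \ref{s:proof} to finish the proof of Theorem \ref{upper}. Section
\ref{s:example} proves Theorem \ref{lower}, and can be read independently.

We close the introduction by reducing Theorem \ref{upper} to a periodic
problem. Let $\T=\R^2/\Z^2$. For $p\in[0,2\pi]^2$, let $L^2_p$ and $H^k_p$ be
the spaces of functions on $\R^2$ with $u(x+m)=e^{ip\cdot m}u(x)$ for
$m\in\Z^2$, normed over one period. Let $N_p(\l,\rho)$ be the counting function
of $-\rho^{-1}\Delta$ on $L^2_p$, and $\bar N(\l,\rho)$ its average over $p$.

\begin{theorem}\label{torus}
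Let $\frac12<s<\gamma\le1$ and $\gamma<\sigma(s)$. There is $c_0>0$ such that,
if $\|\rho-1\|_{C^s(\T)}\le c_0$, then
$$
\bar N(\l,\rho)=\frac{\l^2}{4\pi}\int_\T\rho\,dx+O(\l^{2-\gamma})\,.
$$
\end{theorem}

To deduce Theorem \ref{upper} we may assume $\gamma>s$. Using isothermal
coordinates of class $C^{1+s}$ \cite{Ch}, choose the smooth structure on $M$ so
that $\g=\rho\,\g_0$, with $\g_0$ smooth and $\rho\in C^s$. After decreasing
$s$ slightly, $\rho$ is a limit in $C^s$ of smooth functions. Extend $N$ to an
odd function, and let $\phi\ge0$ be an even Schwartz function of integral $1$
whose Fourier transform has small support. By finite speed of propagation,
$N*\phi(\l)$ is the integral of a density which depends only on the metric in a
small ball. The same density gives $N_p*\phi$. Thus, if two metrics agree
outside a small disc, the difference of their functions $N*\phi$ can be
computed by transplanting a neighborhood of the disc to $\T$.

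Cover $M$ by discs so small that, after dilation and multiplication by a
constant, the conformal factor near each disc extends to a function within
$c_0/2$ of $1$ in $C^s(\T)$. With a partition of unity, change $\rho$ to a
nearby smooth function one disc at a time. Theorem \ref{torus} applies at each
step, and \eqref{weyl} applies at the end. Hence
$N*\phi=\frac{|M|}{4\pi}\l^2+O(\l^{2-\gamma})$. Since $N$ is monotone, taking
differences gives $N(\l+1)-N(\l)=O(\l^{2-\gamma})$, and therefore
$N-N*\phi=O(\l^{2-\gamma})$.

Through Section \ref{s:proof} we work in the setting of Theorem \ref{torus}.
Constants are independent of $\l$ and $p$, and $\l$ is large. Put
$$
h=\l^{-1}\,,\qquad T_0\approx h^{1-\gamma}\,,\qquad \eta_0=h/T_0\,,\qquad
\alpha=s/\gamma\,,
$$
with $T_0\le1$ a power of $2$. Since $s/\sigma(s)=\frac{2s+3}{2s+4}$, we have
$\frac45<\alpha<1$. The remainder we seek is $O(h^{-2}\eta_0)$.

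Write $\rho=\rho_0+V$ by a smooth frequency cutoff, where $\rho_0$ has
frequencies $|k|\le(100h)^{-1}$ and $V$ has frequencies $|k|\ge(200h)^{-1}$.
Then $|V|\lesssim h^s$. Let $P_\mu$, for dyadic $\mu$, be Littlewood--Paley
projections to $\mu/2\le|k|\le2\mu$, and let $\rho_\mu=P_\mu\rho_0$. Only
$\mu\lesssim h^{-1}$ occur, so
\begin{equation}\label{coef}
\|\rho_\mu\|_{L^\infty}\lesssim c_0\,\mu^{-s}\lesssim c_0\,(\mu T_0)^{-\alpha}\,.
\end{equation}
In particular $|\rho_0(x)-\rho_0(x')|\lesssim c_0(|x-x'|/T_0)^\alpha$. Finally,
let
$$
H=-h^2\Delta-\rho_0\,.
$$
Then $N_p(\l,\rho_0)$ and $N_p(\l,\rho)$ are the numbers of nonpositive
eigenvalues of $H$ and of $H-V$ on $L^2_p$.

\section{The force estimate}\label{s:force}
For dyadic $T\in[h,T_0]$ we give $H^2_p$ the Hilbert norm
$$
\|u\|_T^2=\|u\|_{L^2}^2+(T/h)^2\|Hu\|^2_{L^2}\,.
$$
We say that a subspace $\G\subset H_p^2$ satisfies $E(T,K)$ if
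\begin{equation}\label{energy}
\int_{B(x_0,R)}|u|^2\,dx\le K\,\frac RT\,\|u\|_T^2\,,\qquad
u\in\G\,,\quad x_0\in\R^2\,,\quad h\le R\le1\,.
\end{equation}
We always take $K\ge 9$, so that this is automatic for $R\ge T$. In this
section and the next, in any sum over $\mu\ge T^{-1}$ the first projection
$P_{1/T}$ is understood to include all lower frequencies.

\begin{theorem}\label{force}
Suppose that $\G$ satisfies $E(T,K)$, and that $W$ is periodic with frequencies
$|k|\le(10h)^{-1}$. If $c_0$ is small, depending only on $\alpha$, then the form
$\int_\T Wu\bar v\,dx$ on $(\G,\|\cdot\|_T)$ has Hilbert--Schmidt norm at most
$$
C\Bigl(\frac K{hT}\Bigr)^{\frac12}\sum_{\mu\ge1/T}(\mu T)^{-\frac15}\|P_\mu W\|_{L^2}\,.
$$
\end{theorem}

We need an elementary inequality for an overdetermined system in the plane.

\begin{lemma}\label{ode}
Let $e$ be a unit vector, $\frac12\le\zeta\le2$, and $Y\ge1$. Then, with
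$B_r=B(y_0,r)$,
$$
|w(y_0)|\lesssim Y^{-1}\|w\|_{L^2(B_Y)}+\sum_r\Bigl(\|e\cdot\nabla w\|_{L^2(B_r)}
+\|(\Delta+\zeta^2)w\|_{L^2(B_r)}\Bigr)\,,
$$
where the sum is over $r=2^{-j}Y\ge1$, $j\ge0$.
\end{lemma}
\demo
Take $y_0=0$ and $e=(1,0)$. Cutting off a fundamental solution writes the Dirac
mass as $\psi+(\Delta+\zeta^2)\phi$, with $\psi\in C_c^\infty(B_1)$ and
$\phi\in L^2(B_1)$. A bump function of scale $r$, height $r^{-2}$ and integral
zero is the divergence of a bump function of height $r^{-1}$. Telescoping over
$r$, we obtain
$$
e^{\mp i\zeta y_2}\psi=\psi^\pm+\dv v^\pm\,,
$$
where $\psi^\pm$ and $v^\pm$ are supported in $B_Y$ and, with their derivatives,
are $O(Y^{-2})$ and $O(\langle y\rangle^{-1})$ respectively. Multiply by
$e^{\pm i\zeta y_2}$, apply $\partial_2\pm i\zeta$, and subtract the two
identities. Using $\partial_2^2=\Delta-\partial_1^2$, we get
$$
\psi=\phi_0+\partial_1\phi_1+(\Delta+\zeta^2)\phi_2\,,\qquad
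|\phi_0|\lesssim Y^{-2}\,,\quad|\phi_1|+|\phi_2|\lesssim\langle y\rangle^{-1}\,,
$$
with supports in $B_Y$. Now pair with $w$.
\findemo

\noindent{\it Proof of Theorem \ref{force}.}
Let $u_j\in\G$ be finitely many functions, orthonormal for $\|\cdot\|_T$, and let
$G(x_1,x_2)=\sum c_{jk}u_j(x_1)\bar u_k(x_2)$ with $\sum|c_{jk}|^2=1$. Put
$$
f(x,y)=(hT/K)^{\frac12}\,G(x+hy/2,\,x-hy/2)\,,
$$
which is periodic in $x$, and let $f_\mu=P_\mu f$, with $P_\mu$ acting in $x$.
By duality it suffices to show that
$$
m=\sup_{1/T\le\mu\le1/2h}\ \sup_{|y|\le Y_\mu}Y_\mu^{\frac12}\,\|f_\mu(\cdot,y)\|_{L^2}
\lesssim1\,,\qquad Y_\mu=(\mu T)^{\frac25}\,.
$$

Define $F_1,F_2$ in the same way as $f$, with $H$ applied to $G$ in $x_1$ or in
$x_2$. Write $\|\cdot\|_{B}$ for the norm of $L^2(\T\times B)$. Apply
\eqref{energy} in a variable on which $H$ does not act, and integrate in the
other. For every ball $B_r$ of radius $1\le r\lesssim T/h$ this gives
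\begin{equation}\label{apriori}
\|f\|_{B_r}+(T/h)\|F_i\|_{B_r}\lesssim r^{\frac12}\,.
\end{equation}
With $\rho^\pm=\rho_0(x\pm hy/2)$, we have the two equations
\begin{align}
2h\,\nabla_x\cdot\nabla_yf&=-(\rho^+-\rho^-)f-F_1+F_2\,,\label{eq1}\\
\bigl(\Delta_y+\tfrac14h^2\Delta_x+\tfrac12(\rho^++\rho^-)\bigr)f&=-\tfrac12(F_1+F_2)\,.\label{eq2}
\end{align}
By \eqref{eq2} and interior elliptic estimates in $y$, we have
$\|\nabla_yf_\mu\|_{B_r}\lesssim r^{1/2}$ and
$\|f_\mu(\cdot,y)\|_{L^2}\lesssim1$. This handles $\mu=1/T$, and shows that
$m<\infty$.

Fix $\mu>1/T$, put $Y=Y_\mu$, and let $|y_0|\le Y$. Take periodized Schwartz
bump functions $\chi_\nu(x)$ of scale $Y/\mu$, with centers $x_\nu$, with
frequencies $|k|\le\mu/10$, and with $\sum\chi_\nu^2\approx1$. We apply Lemma
\ref{ode} to the $k$-th Fourier coefficient of $\chi_\nu f_\mu$, with $e=k/|k|$
and $\zeta^2=\rho_0(x_\nu)-\frac14h^2|k|^2$, and take the $\ell^2$ norm over $k$
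and $\nu$. The first term of the lemma contributes $O(Y^{-1/2})$.

The terms with $\Delta+\zeta^2$ are estimated by \eqref{eq2}. The errors come
from $F_i$, from $h^2[\Delta_x,\chi_\nu]$, from $[P_\mu,\rho^\pm]$, and from
$\chi_\nu(\rho^\pm-\rho_0(x_\nu))$. They are bounded by $r^{1/2}$ times
$$
\frac hT+\frac{h^2\mu^2}Y+(\mu T)^{-\alpha}+\Bigl(\frac Y{\mu T}\Bigr)^\alpha\lesssim\frac1Y\,.
$$
After summing over $r$ they contribute $O(Y^{-1/2})$.

The terms with $e\cdot\nabla$ are estimated by \eqref{eq1}, divided by $h\mu$.
The errors from $F_i$ and from $\nabla\chi_\nu\cdot\nabla_yf_\mu$ are again
$O(Y^{-1}r^{1/2})$. For $|y|\le2Y$, the part of $(h\mu)^{-1}(\rho^+-\rho^-)$ at
frequency $\mu'$ is bounded by
$$
C c_0\,Y\,(\mu'/\mu)\,(\mu'T)^{-\alpha}\,.
$$
We have $Y^2\le(\mu T)^\alpha$, since $\alpha>\frac45$. By \eqref{apriori}, the
frequencies $\mu'\le64\mu$ therefore contribute $O(Y^{-1/2})$. If $\mu'>64\mu$,
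then after applying $P_\mu$ only the terms $f_{\mu''}$ with
$\mu'/4\le\mu''\le4\mu'$ remain. For these $\mu''\le1/2h$ and $Y_{\mu''}\ge2Y$,
so that $\|f_{\mu''}\|_{B_r}\lesssim r\,m\,(\mu'T)^{-1/5}$. As
$\alpha+\frac15>1$, their total contribution is bounded by a constant times
$$
c_0\,m\,Y^2\sum_{\mu'>\mu}(\mu'/\mu)(\mu'T)^{-\alpha-\frac15}\lesssim c_0\,m\,Y^{-\frac12}\,.
$$
We conclude that $m\lesssim1+c_0m$.
\findemo

\section{Local energy estimates}\label{s:energy}
Let
$$
\beta(T)=\frac1{hT}\Bigl(\frac T{T_0}\Bigr)^{2\alpha}\,.
$$
Since $2\alpha>1$, the sum of $\beta(T')$ over dyadic $T'\le T$ is
$O(\beta(T))$. Also $\beta(T_0)=h^{-2}\eta_0$.

\begin{theorem}\label{good}
There is an absolute constant $K$ such that, if $c_0$ is small, then for each
dyadic $T\in[h,T_0]$ there is a closed subspace $\G_T\subset H^2_p$ of
codimension $O(\beta(T))$ which satisfies $E(T,K)$.
\end{theorem}
\demo
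Let $R\le T$, and let $\chi\ge0$ be a bump function of scale $T$ equal to $1$
on $B(x_0,2T)$. Put $\phi=(R^2+|x-x_0|^2)^{1/2}$ and $b=\chi\nabla\phi$.
Integration by parts gives
\begin{multline*}
2\Re\int Hu\,\bigl(b\cdot\nabla\bar u+\tfrac12(\dv b)\bar u\bigr)\\
=\int2h^2\,\partial_jb_k\Re(\partial_ju\,\partial_k\bar u)
-\tfrac12h^2(\Delta\dv b)|u|^2+(b\cdot\nabla\rho_0)|u|^2\,.
\end{multline*}
The left side, and all terms in which $\chi$ is differentiated, are
$O(T^{-1}\|u\|_T^2)$. We have $\nabla^2\phi\ge R^2\phi^{-3}$ and
$|\Delta^2\phi|\lesssim\phi^{-3}$. Pairing $Hu$ with $wu$, where
$w=\chi R^2\phi^{-3}$, gives
$$
\int w\rho_0|u|^2\le\int w|h\nabla u|^2+C(h/R)^2\int w|u|^2+CT^{-1}\|u\|_T^2\,.
$$
Hence, for $R\ge C_1h$ with $C_1$ a large absolute constant,
\begin{equation}\label{morawetz}
R^{-1}\int_{B(x_0,R)}|u|^2\lesssim T^{-1}\|u\|_T^2+\Bigl|\int(b\cdot\nabla\rho_0)|u|^2\Bigr|\,.
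\end{equation}
We fix $K$ so large that $E(T,K)$ holds on all of $H_p^2$ when $T\le 1000C_1h$,
and holds on any subspace on which the last term in \eqref{morawetz} is at most
$T^{-1}\|u\|_T^2$ for all $x_0$ and all $R\in[C_1h,T]$.

We now argue by induction on $T$. The space $\G_{T/2}$ satisfies $E(T,2K)$, and
we find $\G_T$ inside it. Periodize $b$, and write $b=b'+\sum P_\mu b$, with the
sum over $T^{-1}\le\mu\le(1000h)^{-1}$. Since $|\nabla^jb|\lesssim\phi^{-j}$,
the term $b'$ is dominated by the periodization of
$C\langle(x-x_0)/h\rangle^{-3}$. Also $|\nabla\rho_0|\lesssim c_0h^{-1}$. So
$b'$ contributes $O(c_0KT^{-1}\|u\|_T^2)$ to \eqref{morawetz}, which is
acceptable for small $c_0$.

Splitting $b$ over dyadic annuli about $x_0$ shows that
$\|P_\mu b\|_{L^1}\lesssim\mu^{-2}$. By the sampling theorem,
$$
P_\mu b=\sum_{\nu\in\Z^2/\mu\Z^2}c_{\mu\nu}\psi_{\mu\nu}\,,\qquad
\sum_\nu|c_{\mu\nu}|\lesssim1\,,
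$$
where $\psi_{\mu\nu}$ is the periodization of $\psi(\mu x-\nu)$, and $\psi$ is a
fixed real Schwartz function with frequencies $|k|\le4$. Let
$W=\psi_{\mu\nu}\partial_i\rho_0$. By \eqref{coef} and Bernstein's inequality,
$$
\|P_{\mu'}W\|_{L^2}\lesssim(\mu T_0)^{-\alpha}
\min\bigl(\mu'/\mu\,,\,(\mu'/\mu)^{1-\alpha}\bigr)\,.
$$
By Theorem \ref{force}, the Hermitian form $\int W|u|^2$ on
$(\G_{T/2},\|\cdot\|_T)$ has squared Hilbert--Schmidt norm
$O(\beta(T)(\mu T)^{-2\alpha-2/5})$.

Let $a=\frac12(\alpha-\frac45)$. For each of these forms, remove the
eigenvectors whose eigenvalues exceed $c_1T^{-1}(\mu T)^{-a}$ in absolute value,
and let $\G_T$ be the orthogonal complement of all the removed vectors. If $c_1$
is small, the last term of \eqref{morawetz} is at most $T^{-1}\|u\|^2_T$ on
$\G_T$. The number of vectors removed is bounded by a constant times
$$
\sum_{\mu\ge1/T}\mu^2\cdot T^2(\mu T)^{2a}\cdot\beta(T)(\mu T)^{-2\alpha-\frac25}
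=\beta(T)\sum_{\mu\ge1/T}(\mu T)^{-2a}\lesssim\beta(T)\,.\qed
$$

\begin{corollary}\label{cor}
For $\eta\ge\eta_0$, the operator $H$ has $O(h^{-2}\eta)$ eigenvalues in
$[-\eta,\eta]$. If $\eta_0\le\eta\le1$ and $S=(1+H^2/\eta^2)^{-1/2}$, then
\begin{equation}\label{HS}
\|S\,(h\partial_i\rho_0)\,S\|_{HS}^2\lesssim h^{-2}\eta_0^{2\alpha}\,\eta^{3-2\alpha}\,.
\end{equation}
\end{corollary}
\demo
The first statement is clear for $\eta\ge1$, so we may take $\eta=h/T$. On the
intersection of $\G_T$ with the spectral subspace, \eqref{energy} with $R=h$ and
the interior elliptic estimate give $|u(x)|^2\lesssim(hT)^{-1}\|u\|^2_{L^2}$.
The intersection thus has dimension $O((hT)^{-1})$, and
$\beta(T)\le(hT)^{-1}$.

The left side of \eqref{HS} is the squared Hilbert--Schmidt norm of the form
$\int h\partial_i\rho_0\,u\bar v$ with respect to $\|\cdot\|_T$. Its restriction
to $\G_T$ contributes $O(\eta^2\beta(T))$, by Theorem \ref{force} and
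\eqref{coef}. Since $h\partial_i\rho_0=[H,h\partial_i]$, the form has norm
$O(\eta)$. The remaining part has rank $O(\beta(T))$, so it too contributes
$O(\eta^2\beta(T))$.
\findemo

\section{The trace identity}\label{s:trace}
\begin{theorem}\label{low}
With $c=(4\pi h^2)^{-1}\int_\T\rho\,dx$, we have
$\bar N(\l,\rho_0)=c+O(h^{-2}\eta_0)$.
\end{theorem}
\demo
Identify $L_p^2$ with $L^2(\T)$, so that $-ih\nabla$ becomes
$\Xi=h(-i\nabla+p)$. Let $\Tr$ denote the trace averaged over $p$. For
$0<\arg z<\frac54\pi$ and $t\ge0$, put
$$
\RR=(\Xi^2-z\rho_0-it)^{-1}\,,\qquad\phi(z,t)=\Tr\RR^2\,,\qquad
E(z,t)=\sum_j\Tr\,[\Xi_j,\RR]\,[\Xi_j,\RR^2]\,.
$$
The numerical range shows that $\|\RR\|\lesssim(d+t)^{-1}$, where $d$ is the
distance from $z$ to $[0,\infty)$.

The trace of $\Xi_j\RR^2$ is periodic in $p$, so its derivative in $p_j$ has mean
zero. This gives $\phi=2\sum_j\Tr(\Xi_j\RR\,\Xi_j\RR^2)$, and hence
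$E=\phi-2\Tr(\Xi^2\RR^3)$. Substituting $\Xi^2=\RR^{-1}+z\rho_0+it$, we find
\begin{equation}\label{homog}
E=-(1+z\partial_z+t\partial_t)\,\phi\,.
\end{equation}
Let $\nu$ be the eigenvalue counting measure of $\rho_0^{-1}\Xi^2$, averaged over
$p$, so that $\bar N(\l,\rho_0)=\nu([0,1])$. Let
$$
m(z)=\int(e-z)^{-2}\,d\nu(e)=\Tr(\rho_0\RR\rho_0\RR)\big|_{t=0}\,.
$$
Direct differentiation gives
$\partial_t^2\Tr(\rho_0\RR\rho_0\RR)=-\partial_z^2\phi$, and so
$m=-\int_0^\infty t\,\partial_z^2\phi\,dt$. There are no boundary terms, as
$\Tr(\rho_0\RR\rho_0\RR)=O(t^{-1})$ for fixed $z$ and $h$, with corresponding
bounds on its derivatives. Differentiating \eqref{homog} twice in $z$ and
integrating against $t\,dt$, we obtain
\begin{equation}\label{sumrule}
(zm)'=\int_0^\infty t\,\partial_z^2E\,dt\,.
\end{equation}

Now $|E|\lesssim\|\RR\|\sum_j\|[\Xi_j,\RR]\|_{HS}^2$, averaged over $p$, and
$[\Xi_j,\RR]=-iz\RR\,(h\partial_j\rho_0)\RR$. Put $A=h^{-2}\eta_0^{2\alpha}$.
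Suppose first that $d+t\approx|z|+t\gtrsim1$. Then
$\|\RR\|_{HS}^2\lesssim h^{-2}(|z|+t)^{-1}$, and since
$|h\nabla\rho_0|\lesssim\eta_0^\alpha$ we get
$$
|E|\lesssim A\,|z|^2(|z|+t)^{-4}\,.
$$
Suppose next that $|z-1|\lesssim d$ and $\eta_0\lesssim d+t\lesssim1$. Take
$\eta\approx d+t$ in Corollary \ref{cor}. Both $S^{-1}\RR$ and $\RR S^{-1}$ have
norm $O(\eta^{-1})$, so
$$
|E|\lesssim A\,(d+t)^{-2-2\alpha}\,.
$$

Let $\Gamma$ be the polygonal path with successive vertices $1+i\eta_0$, $1+i$,
$-1+i$, $-1-i$, $1-i$, $1-i\eta_0$. By \eqref{sumrule} and Cauchy's estimates,
$|(zm)'|\lesssim Ad^{-2-2\alpha}$ on the upper half of $\Gamma$, and
$|(zm)'|\lesssim A|z|^{-2}$ on the ray $1+i[1,\infty)$. The leading term of
Weyl's law for the smooth function $\rho_0$, with $h$ fixed, shows that
$zm\to-c$ along this ray. Here we use $\int\rho_0=\int\rho$. Integrating from
infinity, and using $m(\bar z)=\overline{m(z)}$, we have
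$|m+c/z|\lesssim Ad^{-1-2\alpha}$ on $\Gamma$. Therefore
$$
\int_\Gamma|z-1|\,|m+c/z|\,|dz|\lesssim A\,\eta_0^{1-2\alpha}=h^{-2}\eta_0\,.
$$

We finish by the method of Pleijel \cite{Pl}. Closing the contour shows that for
$e\ge0$,
$$
\frac1{2\pi i}\int_\Gamma\frac{z-1}{(e-z)^2}\,dz
=1_{[0,1]}(e)+O\bigl(\langle(e-1)/\eta_0\rangle^{-2}\bigr)\,.
$$
Integrate this against $d\nu-c\,de$, noting that
$\int_0^\infty(e-z)^{-2}de=-1/z$. On the span of the eigenfunctions with
$|e-1|\le\eta$ we have $\|Hu\|\lesssim\eta\|u\|$. Corollary \ref{cor} thus gives
$\nu(\{|e-1|\le\eta\})\lesssim h^{-2}\eta$ for $\eta\ge\eta_0$, and the error
term contributes $O(h^{-2}\eta_0)$.
\findemo

\section{The tube construction}\label{s:tube}
Fix a small $\eps>0$, and put
$$
L=h^{-\eps}\,,\qquad\delta_*=h^{\frac{2s}{2s+3}}\,,\qquad R_*=h/\delta_*\,.
$$
We consider wave packets of width $R$, where $Lh\lesssim R\le R_*/L$. The
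associated angle, time, and small parameter are
$$
\delta=h/R\,,\qquad\tau=R^2/h\,,\qquad
\kappa=(R/R_*)^{s+\frac32}=h^{-\frac32}R^{s+\frac32}\le L^{-2}\,.
$$
One checks, using $\frac12<s<1$ and $R\le R_*$, that
\begin{equation}\label{numerology}
R^s=\kappa\delta^{\frac32}\,,\qquad\tau R^{s-1}=\kappa\delta^{\frac12}\,,\qquad
\tau^{2s}\le\kappa\delta\le\delta_*\,.
\end{equation}

The first lemma says that integration along a Lipschitz family of curves gains
almost half a derivative. For $z=(x,\omega)\in\T\times S^1$ and $0\le t\le\tau$,
let
$$
\Gamma(t,z)=x+\int_0^t\bigl(r(x)\omega+w(t',z)\bigr)\,dt'\,,
$$
where $\frac12\le r\le2$, and
\begin{equation}\label{family}
|w|\lesssim\delta^{\frac12}\,,\qquad
\tau|\nabla r|+\tau|\nabla_xw|+|\partial_\omega w|\lesssim L^{-1}\,.
\end{equation}
Only measurability is required of $w$ in $t$.

\begin{lemma}\label{xray}
Let $W$ be periodic, with frequencies $\mu/2\le|k|\le2\mu$. If
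$I=[t_0,t_1]\subset[0,\tau]$ and $\mu|I|\le\delta^{-1}$, then
$$
\Bigl\|\,\sup_{t\in I}\Bigl|\int_{t_0}^tW(\Gamma(t',z))\,dt'\Bigr|\,\Bigr\|_{L^2(dz)}
\lesssim L\,(|I|/\mu)^{\frac12}\,\|W\|_{L^2}\,.
$$
\end{lemma}
\demo
The map $x\mapsto\Gamma(t,x,\omega)$ is bi-Lipschitz on $\T$, so
$\|W(\Gamma(t,\cdot))\|_{L^2}\lesssim\|W\|_{L^2}$. This proves the lemma for
$\mu|I|\le1$. Let $A(\ell)$ be the supremum of $\|\int_IW(\Gamma)\,dt\|_{L^2}$
over $|I|\le\ell$ and over normalized $W$ with the given frequency support.
Integration by parts in $t$ shows that inserting a weight $m(t,z)$ with
$|m|+\ell|\partial_tm|\le1$ increases this bound by a factor of at most $2$.

Let $K$ be a large constant, and $1\le\mu\ell\le\delta^{-1}$. Write $A=A(\ell)$.
Let $Z'$ and $Z''$ be the integrals of $W(\Gamma)$ over intervals $I'$ and $I''$
of length at most $\ell$, with left endpoints $t'$ and $t'+n\ell$, where
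$1\le n\le K$. We claim that
\begin{equation}\label{correl}
|\langle Z',Z''\rangle|\lesssim n^{-1}A^2+(\ell/\mu)^{\frac12}A\,.
\end{equation}
With $J=\partial_x\Gamma(t')$, define the vector field
$$
\VV=\det J\,\bigl(\partial_\omega-(J^{-1}\partial_\omega\Gamma(t'))\cdot\nabla_x\bigr)\,.
$$
Changing variables to $(\Gamma(t'),\omega)$ shows that $\int\VV f\,dz=0$ for
Lipschitz $f$, and that $\VV\Gamma(t')=0$. By \eqref{family},
$\partial_t\VV\Gamma=r\omega^\perp+O(L^{-1})$. It follows that
$\|\VV Z'\|\lesssim\mu\ell A$. It also follows, since $K\le L$, that
$\VV\Gamma-n\ell r\omega^\perp$ is $O(\ell)$ on $I''$, with bounded derivative
in $t$.

Let $\widetilde W=\mu\nabla\Delta^{-1}W$, so that
$$
\mu W=\omega\cdot(\omega\cdot\nabla)\widetilde W+\omega^\perp\cdot(\omega^\perp\cdot\nabla)\widetilde W\,.
$$
Along $\Gamma$ we have
$r(\omega\cdot\nabla)\widetilde W=\partial_t(\widetilde W(\Gamma))-(w\cdot\nabla)\widetilde W$.
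The first term therefore contributes
$O(\mu^{-1}+\delta^{1/2}\ell)=O((\ell/\mu)^{1/2})$ to $Z''$, in $L^2$. For the
second, let $\widetilde Z=\int_{I''}\widetilde W(\Gamma)\,dt$. Then
$$
\VV\widetilde Z=n\ell r\int_{I''}(\omega^\perp\cdot\nabla)\widetilde W(\Gamma)\,dt+O_{L^2}(\mu\ell A)\,.
$$
Hence $Z''=(\mu n\ell r)^{-1}\omega^\perp\cdot\VV\widetilde Z$, up to an error
$O(n^{-1}A+(\ell/\mu)^{1/2})$ in $L^2$. Integrating by parts with $\VV$ gives
\eqref{correl}.

Summing \eqref{correl} over pairs of subintervals gives
$$
A(K\ell)^2\le CK\log K\,A(\ell)^2+CK^3\ell/\mu\,.
$$
Choose $K$ with $C\log K\le K^\eps$, and iterate from $\ell=\mu^{-1}$. We obtain
$A(\ell)^2\lesssim L\ell/\mu$. Finally, decompose $[t_0,t]$ into dyadic
subintervals of $I$, down to length $\mu^{-1}$, and bound the largest term of each
length by the square sum. This inserts the supremum over $t$ at the cost of a
logarithm.
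\findemo

For a Schwartz function $a$ and $z=(x,\xi)\in\R^2\times\R^2$, define
$$
\phi^a_z(x')=R^{-1}a\bigl((x'-x)/R\bigr)\,e^{i\xi\cdot(x'-x)/h}\,,\qquad
\|f\|_{x}=\bigl\|\langle(\,\cdot-x)/R\rangle^2f\bigr\|_{L^2(\R^2)}\,.
$$
Let $a_t=e^{it\Delta/2\tau}a$. We use the measure $dz=(2\pi h)^{-2}dx\,d\xi$, with
$x$ restricted to one period. Let $\rho^R=\rho_0-\sum_{\mu>1/R}\rho_\mu$, and let
$\Phi_tz=(x(t),\xi(t))$ be the flow
$$
\dot x=\xi\,,\qquad\dot\xi=\tfrac12\nabla\rho^R(x)\,.
$$
It preserves $dz$ and the function $e(z)=|\xi|^2-\rho^R(x)$.

\begin{lemma}\label{tubes}
Fix $C_1$. There is a periodic subset $\ZZ$ of the shell $\{|e|\le C_1\delta\}$,
whose complement in the shell has measure $O(L^3\kappa\delta h^{-2})$, with the
following properties for $0\le t\le\tau$.

{\rm(a)} If $z,z'\in\ZZ$, then $|\xi(t)-\xi|\lesssim\delta^{1/2}$, and
$$
\bigl|(\xi(t)-\xi'(t))-(\xi-\xi')\bigr|\lesssim\kappa^{\frac12}\bigl(\tau^{-1}|x-x'|+|\xi-\xi'|\bigr)\,.
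$$

{\rm(b)} If $z\in\ZZ$, and $a$ lies in a bounded set of Schwartz functions, there
are functions $\psi(t)$ and a real phase $S(t)$, with $\psi(0)=\phi_z^a$ and
$$
\bigl\|\psi(t)-e^{iS(t)/h}\phi^{a_t}_{\Phi_tz}\bigr\|_{x(t)}
+h^{-1}\int_0^\tau\bigl\|(ih\partial_t-\tfrac12H)\psi\bigr\|_{x(t')}\,dt'\lesssim\kappa^{\frac12}\,.
$$
\end{lemma}
\demo
Let $\tau_\mu=\tau\min(1,(R\mu)^{-2})$, so that $\mu\tau_\mu\le\delta^{-1}$.
Divide $[0,\tau]$ into the least number of equal intervals $I$ of length at most
$\tau_\mu$, with left endpoints $t_I$. Put $\ell=\max(R,\mu^{-1})$, and
\begin{align*}
X_{\mu,I}(z,y)&=\sum_{|\beta|\le4}\mu^{-|\beta|}\sup_{t\in I}
\Bigl|\int_{t_I}^t\partial^\beta\rho_\mu(x(t')+y)\,dt'\Bigr|\,,\\
Q_\mu(z)^2&=\frac{|I|}\tau\sum_I\int\ell^{-2}\langle y/\ell\rangle^{-4}X_{\mu,I}(z,y)^2\,dy\,.
\end{align*}
Let $\ZZ$ be the set of $z$ in the shell for which, for all $\mu$,
\begin{equation}\label{gooddef}
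Q_\mu(z)\le q_\mu=\kappa^{-\frac12}\mu^{-s}(\tau_\mu/\mu)^{\frac12}\,.
\end{equation}

For any $z$ in the shell, let $t_*(z)\le\tau$ be the largest time such that
\eqref{gooddef} holds for all $\mu\le1/R$ when the supremum is restricted to
$t\le t_*(z)$. Let $I_\mu(t,y)=\int_0^t\rho_\mu(x(t')+y)\,dt'$. By Sobolev
embedding in $y$,
\begin{equation}\label{Ibound}
|\partial_y^\beta I_\mu(t,y)|\lesssim\mu^{|\beta|}q_\mu\langle\mu y\rangle^2\,,\qquad
|\beta|\le2\,,\quad\mu\le1/R\,,\quad t\le t_*(z)\,.
\end{equation}
We also have $\sum_{\mu\le1/R}\mu^2q_\mu\lesssim\kappa^{1/2}\tau^{-1}$.

We prove (a) under the weaker assumption that $t\le t_*(z),t_*(z')$. By
\eqref{Ibound} and \eqref{numerology},
$$
|\xi(t)-\xi|\lesssim\sum_{\mu\le1/R}\min(\tau\mu^{1-s},\mu q_\mu)
\lesssim\kappa^{-\frac12}\tau^s\le\delta^{\frac12}\,.
$$
Let $y(t)=x'(t)-x(t)$, and let $\Lambda$ be the maximum of $|y|+\tau|\dot y|$ on
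$[0,t]$. The contribution of $\rho_\mu$ to $\dot y(t)-\dot y(0)$ is
$O(\mu^2q_\mu\Lambda)$. If $\mu\Lambda\ge1$, this follows from \eqref{Ibound}
applied to each curve. If $\mu\Lambda<1$, it follows from \eqref{Ibound} and
$$
\int_0^t\nabla\rho_\mu(x')-\nabla\rho_\mu(x)\,dt'
=\nabla I_\mu(t,y(t))-\nabla I_\mu(t,0)-\int_0^t\nabla^2I_\mu(t',y)\,\dot y\,dt'\,.
$$
Thus $|\dot y(t)-\dot y(0)|\lesssim\kappa^{1/2}\Lambda/\tau$, and likewise at
earlier times. Since $\kappa$ is small, $\Lambda\lesssim|y(0)|+\tau|\dot y(0)|$,
and (a) follows.

Next we bound the measure of the complement of $\ZZ$. Fix a level $e=E$, on which
$\xi=r(x)\omega$ with $r=(\rho^R+E)^{1/2}$. By \eqref{numerology},
$\tau|\nabla r|\lesssim\kappa$. For each $t$, consider $w(t,z)=\xi(t)-\xi$ on the
set $\{t_*\ge t\}$. It is $O(\delta^{1/2})$, and has Lipschitz constant
$O(\kappa^{1/2})$ for the metric $\tau^{-1}|x-x'|+|\omega-\omega'|$. Extend each
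component to $\T\times S^1$ by McShane's formula, and truncate at height
$C\delta^{1/2}$. This gives a family $\Gamma$ satisfying \eqref{family}, with
$\Gamma(t,z)=x(t)$ for $t\le t_*(z)$.

Define $\widetilde Q_\mu$ like $Q_\mu$, using $\Gamma$. Lemma \ref{xray}, applied
to translates of derivatives of $\rho_\mu$, gives
$\|\widetilde Q_\mu\|_{L^2}\lesssim L\kappa^{1/2}q_\mu$. So outside a subset of
$\T\times S^1$ of measure $O(L^3\kappa)$, we have $\widetilde Q_\mu<q_\mu$ for all
$\mu$. For such $z$, continuity forces $t_*(z)=\tau$, and then
$Q_\mu=\widetilde Q_\mu$ and $z\in\ZZ$. Integrating over $E$ gives the stated
bound.

For (b), let $y$ be the displacement from $x(t)$, and put
$$
\psi=e^{i(S+\xi(t)\cdot y+\Theta(t,y))/h}\,\mathbf a\,,\qquad
\mathbf a=R^{-1}a_t(y/R)\,,\qquad
S=\tfrac12\int_0^t\bigl(|\xi|^2+\rho^R(x)\bigr)\,dt'\,,
$$
with $\Theta$ real. Up to the phase factor, $(ih\partial_t-\frac12H)\psi$ equals
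\begin{equation}\label{wkb}
\bigl(U-\partial_t\Theta-\tfrac12|\nabla\Theta|^2+\tfrac{ih}2\Delta\Theta\bigr)\mathbf a
+ih\nabla\Theta\cdot\nabla\mathbf a\,,
\end{equation}
where $U=U_0+\sum_{\mu>1/R}U_\mu$, with $U_\mu=\frac12\rho_\mu(x(t)+y)$ and
$$
U_0=\tfrac12\bigl(\rho^R(x(t)+y)-\rho^R(x(t))-y\cdot\nabla\rho^R(x(t))\bigr)\,.
$$
We take $\Theta=\Theta_0+\sum_{\mu>1/R}\Theta_\mu$, where
$$
\Theta_0=\int_0^tU_0\,dt'\,,\qquad
\Theta_\mu=\int_{t_I}^tU_\mu\,dt'-\frac{t-t_I}{|I|}\int_IU_\mu\,dt'\quad\text{for }t\in I\,.
$$
By \eqref{Ibound},
$R^j|\nabla^j\Theta_0|\lesssim\kappa^{1/2}h\langle y/R\rangle^4$ for $j\le2$. For
$\mu>1/R$ we have $q_\mu=\kappa^{1/2}h(R\mu)^{-s-3/2}$. So by \eqref{gooddef}, in
the norm of $L^2(\tau^{-1}R^{-2}\langle y/R\rangle^{-4}dt\,dy)$,
$$
\sum_{j\le2}R^j\|\nabla^j\Theta_\mu\|+\tau\|U_\mu-\partial_t\Theta_\mu\|
\lesssim\kappa^{\frac12}h\,(R\mu)^{\frac12-s}\,.
$$
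At each fixed time, the corresponding norm of $\Theta_\mu$ in $y$ is
$O(R\mu q_\mu)$. Both bounds are summable over $\mu$, since $s>\frac12$. Now (b)
follows from \eqref{wkb} and the decay of $\mathbf a$. For the term
$|\nabla\Theta|^2$ we use the embedding $H^1\subset L^4$ on balls of radius $R$.
\findemo

\section{Proof of Theorem \ref{torus}}\label{s:proof}
It remains to restore the high frequency part $V$ of the metric.

\begin{theorem}\label{high}
For each $p$ there is a subspace of $H^1_p$, of codimension $O(h^{-2}\eta_0)$, on
which
$$
|\langle Vu,u\rangle|\le\tfrac12\langle(|H|+\eta_0)u,u\rangle\,.
$$
\end{theorem}

On this subspace, $H-V$ is negative where $H<-2\eta_0$ and positive where
$H>2\eta_0$. By the min-max principle and Corollary \ref{cor},
$N_p(\l,\rho)-N_p(\l,\rho_0)=O(h^{-2}\eta_0)$. Together with Theorem \ref{low},
this proves Theorem \ref{torus}.

\medskip

\noindent{\it Proof of Theorem \ref{high}.}
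For dyadic $T\in[h,T_0]$, let $\Pi_T$ be the spectral projection onto
$h/2T<|H|\le h/T$, except that $\Pi_{T_0}$ projects onto $|H|\le\eta_0$. On the
rest of the spectrum $|H|\ge\frac12$. Terms involving that part are negligible,
since $|V|\lesssim h^{s-1/2}\eta_0^{1/2}$. Let $\mathcal K_T$ be the space of $u$
in the range of $\Pi_T$ such that $u$ and $Hu$ lie in $\G_T$. The conditions
$\Pi_Tu\in\mathcal K_T$ have total codimension $O(h^{-2}\eta_0)$.

Fix $T\ge T'$, and put $\eta=h/T$ and $\eta'=h/T'$. There are $O(|\log h|^2)$ such
pairs. It therefore suffices to show that, for some $c>0$, the form
$\langle Vu,v\rangle$ on $\mathcal K_T\times\mathcal K_{T'}$ has norm
$O(h^c(\eta\eta')^{1/2})$ after imposing $J\approx(LhT_0)^{-1}$ linear conditions.

Let $\chi$ be a radial bump function equal to $1$ for $|\xi|\le2$. The operator
$H$ is coercive on the range of $1-\chi(hD)$, and its commutator with $\chi(hD)$
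is $O(h^s)$. So $\|(1-\chi(hD))u\|\lesssim(\eta+h^s)\|u\|$ on $\mathcal K_T$. As
$h^s(\eta'+h^s)\lesssim h^{s-1/2}(\eta\eta')^{1/2}$, we may insert $\chi(hD)$ in
front of $u$ and $v$.

Let $u_j$ and $v_j$, $j\le J$, be the first $J$ singular vectors of the resulting
form. If there are fewer than $J$, there is nothing to prove. Put $w_j=\bar v_j$
and $G=\sum u_j(x_1)w_j(x_2)$. By the frequency support of $V$, the sum of the
first $J$ singular values is $\int V(x)\,(\Psi G)(x,x)\,dx$. Here
$\Psi=\Psi(hD_1,hD_2)$ is a fixed multiplier, with smooth compactly supported
symbol $\Psi(\xi,\xi')$ which vanishes near $\xi+\xi'=0$. We will prove that, with
an absolute constant $C$,
\begin{equation}\label{main}
\|(\Psi G)(x,x)\|^2_{L^2(\T)}\lesssim L^C\mathcal E\,,\qquad
\mathcal E=\frac{\delta_*}{h^2TT'}+\frac{\delta_1J}{hT}\,,\qquad
\delta_1=\max(\delta_*,\sqrt{\eta'}\,)\,.
\end{equation}
Since $s>\frac12$, we have $h/\delta_*^2\le h^{1-s}\lesssim T_0$, and so
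$\delta_1T'\lesssim\delta_*T_0$. By \eqref{main}, the square of the $J$-th
singular value, divided by $\eta\eta'$, is then bounded by a constant times
$$
L^{C+2}h^{2s-2}\delta_*T_0^2\approx L^{C+2}h^{2(\sigma(s)-\gamma)}\,.
$$
This is a positive power of $h$ if $\eps$ is small, as required.

We turn to \eqref{main}. As in \eqref{apriori}, the integral of $|G|^2$ over any
set $|x_1-x_2-x_0|\le R$, with $x_1$ in one period and $h\le R\le1$, is $O(JR/T)$.
Decompose $\Psi=\sum\Psi_\theta$ dyadically, with $|\xi-\xi'|\approx\theta$ on the
support of $\Psi_\theta$, and $\theta_0\le\theta\lesssim1$ for
$\theta_0=\min(L^2\delta_1,1)$. The first piece contains all
$|\xi-\xi'|\lesssim\theta_0$. Bernstein's inequality in $x_1-x_2$ gives
\begin{equation}\label{bern}
\|(\Psi_\theta G)(x,x)\|_{L^2}^2\lesssim(\theta/h)^2\int_{|x_1-x_2|\le Lh/\theta}|\Psi_\theta G|^2+O(h^\infty)\,.
\end{equation}
For $\theta=\theta_0$ this is $O(L\theta_0J/hT)$, which is acceptable. Fix a larger
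$\theta$.

Put $L_1=h^{-\eps^2}$. We use windows $a$ of unit $L^2$ norm, with $\hat a$
supported in the unit ball, from a bounded set of Schwartz functions. Fix one such
window, and write $\phi_z=\phi^a_z$. For a large constant $n$, let $\Omega_n(R)$ be
the set of $(z,z')$ with
$$
|x-x'|\le nL_1R\,,\quad|\xi|,|\xi'|\le n\,,\quad|\xi+\xi'|\ge n^{-1}\,,\quad
n^{-1}\theta\le|\xi-\xi'|\le n\theta\,,
$$
taken modulo simultaneous lattice translations. For $R\ge Lh/\theta$, define
$$
D_n(R)=R^{-2}\int_{\Omega_n(R)}|\langle G,\phi_z\otimes\phi_{z'}\rangle|^2\,dz\,dz'\,.
$$
The wave packet transform is an isometry. The change from one window to another,
or between scales $R$ and $LR$, is thus a contraction on $L^2$. It moves
frequencies by $O(h/R)=o(\theta)$, and moves positions by at most $L_1$ times the
larger scale, up to $O(h^\infty)$. We may therefore make such changes at the cost
of increasing $n$. For the same reasons, the right side of \eqref{bern} is
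$O(L^2D_n(Lh/\theta))+O(h^\infty)$, and
\begin{equation}\label{trivial}
D_n(R)\lesssim L_1J/(RT)\,.
\end{equation}
We claim that, if $Lh/\theta\le R\le h/(L\delta_1)$, then for some constant $n'$
\begin{equation}\label{recursion}
D_n(R)\lesssim L_1^2\,D_{n'}(LR)+L^4\mathcal E\,.
\end{equation}
After at most $\eps^{-1}$ applications of \eqref{recursion} we reach
$R>h/(L\delta_1)$, where \eqref{trivial} is $O(L^2\mathcal E)$. Since
$L_1^{2/\eps}=L^2$, this proves \eqref{main}.

To prove \eqref{recursion} we use the notation of Section \ref{s:tube}. Note that
$\tau\le T'\le T$ and $\delta\le\theta/L$. For a function $f$, let $\mathbf u(f)$
and $\mathbf w(f)$ be the vectors in $\mathbb C^J$ with components
$\langle u_j,f\rangle$ and $\langle w_j,f\rangle$. Then
$\langle G,f\otimes f'\rangle=\mathbf u(f)\cdot\mathbf w(f')$. By \eqref{energy}
and the definition of $\mathcal K_T$, for every $x_0$ and every
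$\mathbf c\in\mathbb C^J$,
\begin{gather}
|\mathbf u(f)|^2+\eta^{-2}|\mathbf u(Hf)|^2\lesssim(R/T)\,\|f\|_{x_0}^2\,,\label{B1}\\
\int_{|x-x_0|\lesssim LR}|\mathbf c\cdot\mathbf u(\phi_z)|^2\,dz\lesssim L\,(R/T)\,|\mathbf c|^2\,.\label{B2}
\end{gather}
The same bounds hold for $\mathbf w$, with $T'$ and $\eta'$.

Let $0\le t\le\tau$. We show that, for suitable unimodular factors $c_z$,
\begin{equation}\label{transport}
\int_{|\xi|\le n}\bigl|\mathbf u(\phi_z^{a_{-t}})-1_\ZZ(z)\,c_z\,\mathbf u(\phi_{\Phi_tz})\bigr|^2\,dz
\lesssim L^3\,\frac{\delta_*R}{h^2T}+\frac{\tau^2J}{T^2}\,.
\end{equation}
For $z\in\ZZ$, take $\psi$ from Lemma \ref{tubes}(b), with initial window $a_{-t}$,
and integrate the time derivative of $\mathbf u(\psi)$. By \eqref{B1} and
$\tau\eta/h\le1$, the difference in \eqref{transport} is bounded by a constant
times
$$
(\kappa R/T)^{\frac12}+h^{-1}\int_0^t\bigl|\mathbf u\bigl(H\phi^{a_{t'-t}}_{\Phi_{t'}z}\bigr)\bigr|\,dt'\,.
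$$
The first term is acceptable, since the shell has measure $O(\delta h^{-2})$ and
$\kappa\delta\le\delta_*$. The second has squared $L^2$ norm at most
$(\tau/h)^2\eta^2J$, by the isometry property and the invariance of $dz$. The rest
of the shell is handled by \eqref{B1} and its small measure.

Outside the shell, if $C_1$ is large depending on $n$, we can write
$\phi_z^{a_{-t}}=(-h^2\Delta-\rho^R(x))f_z$. Here $e(z)f_z$ is a wave packet whose
window lies in a bounded set of Schwartz functions. Thus
$$
\phi_z^{a_{-t}}=Hf_z+(\rho_0-\rho^R(x))f_z\,.
$$
Such packets satisfy Bessel's inequality up to a constant, by Schur's test. So the
first term contributes $O(\delta^{-2}\eta^2J)=O(\tau^2J/T^2)$. By \eqref{B1}, the
second contributes $O(R^{2s}\delta^{-1}h^{-2}R/T)$, and
$R^{2s}\delta^{-1}\le\delta_*$ by \eqref{numerology}. This proves
\eqref{transport}. The same bound holds for $\mathbf w$, with $T'$.

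Let $(t,t')$ range over the rectangle $[0,cLR/\theta]\times[0,cLR]$, with $c$ small,
so that $t+t'\le\tau$. In $D_n(R)$, change the windows to $a_{-t}$ and $a_{-t-t'}$,
increasing $n$. Then apply \eqref{transport} first to $\mathbf u$ and then to
$\mathbf w$. In each case the error is paired with the other factor by means of
\eqref{B2}. In the second step this is permitted because, by Lemma \ref{tubes}(a),
the points $x(t)$ with $z\in\ZZ$ and $(z,z')\in\Omega_n(R)$ lie in a ball of radius
$O(LR)$ when $z'$ is fixed. The errors contribute to $D_n(R)$ at most a constant
times
$$
L^4\frac{\delta_*}{h^2TT'}+L\,\frac{\tau J}{RTT'}\lesssim L^4\mathcal E\,,
$$
since $\tau/(RT')=R\eta'/h^2\le\delta_1/h$. With $\Omega=\Omega_n(R)\cap\ZZ^2$ for
the increased value of $n$, the original quantity is thus bounded by a constant
times
\begin{equation}\label{moved}
R^{-2}\int_\Omega|\langle G,\phi_{\Phi_tz}\otimes\phi_{\Phi_{t+t'}z'}\rangle|^2\,dz\,dz'+L^4\mathcal E\,.
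\end{equation}

It remains to average over $(t,t')$. Let $(z,z')\in\Omega$. Over times of size
$LR$, of either sign, the velocity changes by $O(LR^s)=o(\delta)$. With Lemma
\ref{tubes}(a) this gives, for $0\le t\le cLR/\theta$ and $|t'|\le LR$,
\begin{align*}
\xi(t)-\xi'(t+t')&=\xi-\xi'+o(\theta)\,,\\
x(t)-x'(t+t')&=x-x'+t(\xi-\xi')-t'\xi'+o(t\theta+|t'|)\,.
\end{align*}
Also $|\xi|^2-|\xi'|^2=O(\delta+(L_1R)^s)=o(\theta)$. Since $|\xi+\xi'|\gtrsim1$, it
follows that $|\xi\wedge\xi'|\gtrsim\theta$, and so
$|t(\xi-\xi')-t'\xi'|\approx t\theta+|t'|$.

We draw two conclusions. First, $(\Phi_tz,\Phi_{t+t'}z')$ has spatial separation
$O(LR)$, and satisfies the frequency conditions with a larger $n$. Second, it can
lie in $\Omega$ again only if $t\theta+|t'|\lesssim L_1R$. By the group property, a
given pair therefore lies in the image of $\Omega$ only for a set of $(t,t')$ of
measure $O(L_1^2R^2/\theta)$. The whole rectangle has measure
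$\approx L^2R^2/\theta$. Since the flow preserves $dz$, the average of the first
term in \eqref{moved} is bounded, after a change of scale to $LR$, by a constant
times
$$
R^{-2}(L_1/L)^2\,(LR)^2D_{n'}(LR)+O(h^\infty)\,.
$$
This proves \eqref{recursion}, and completes the proof.
\findemo

\section{Proof of Theorem \ref{lower}}\label{s:example}
We first work on $\R^2$, with the wavelength scaled to $1$. Fix a small $\eps>0$,
let $\delta\to0$, and put
$$
B=\delta^{-\eps}\,,\qquad A=B^5\,,\qquad b=\delta^{2+s}\,,\qquad
\eta=bB^{-7}\,,\qquad h^s=B^3\delta^{s+\frac32}\,.
$$
Then $b=h^{\sigma(s)+O(\eps)}$. Since $\frac12<s<s_*$, for small $\eps$ both
$h/\eta$ and $A^2\delta^{s-1/2}$ are positive powers of $\delta$. We call an error
negligible if it is $O(\delta^N)$, where $N$ can be made as large as we wish.

The indices $j,l$ run over the integers with $|j|A\delta\le10^{-2}$. Let
$$
k_j=\delta\,(-jA\delta,1)\,,\qquad V_1=B\delta^2\sum_l\epsilon_l\cos(k_l\cdot x)\,,\qquad
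H_1=-\Delta-1-V_1\,.
$$
Choosing the signs $\epsilon_l$ at random, and applying Hoeffding's inequality on a
fine net, we may assume that on $|x|\le h^{-1}$
\begin{equation}\label{V1}
|V_1|+\delta^{-1}|\nabla V_1|\lesssim B^2\delta^{\frac32}\,.
\end{equation}

Fix $j$, and a number $y_0\in\pi\Z$ with $\epsilon_j\cos y_0=1$. We use the
coordinates
$$
t=A\delta^2x_1\,,\qquad Y=B^{\frac14}(k_j\cdot x-y_0)\,,
$$
in which $k_l\cdot x=B^{-1/4}Y+y_0-(l-j)t$. Consider sums
$f=\sum f_m(Y)e^{imt}$ over $|m|\lesssim(A\delta)^{-1}$. We write $f\in\mathcal F$
if $f_0$ and $B^{-1}f_m$, $m\ne0$, are uniformly bounded in Schwartz space. We
write $f\in\mathcal W$ if the same holds for $f_0$ and $B^{-3/2}Amf_m$. Let
$\phi_0$ be the normalized ground state of
$\LL_0=|k_j/\delta|^2D_Y^2+\frac12Y^2$, with eigenvalue $e_0$.

\begin{lemma}\label{guide}
There is $\xi_j\perp k_j$, with $\xi_{j,1}>0$ and $|\xi_j|^2=1+O(B\delta^2)$, and
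there are $\psi\in\phi_0+B^{-1/2}\mathcal W$, $w\in\mathcal W$, and
$q_j=1+O(B^{-1/2})$, such that up to negligible errors
$$
H_1(e^{i\xi_j\cdot x}\psi)=0\,,\qquad
H_1(e^{i\xi_j\cdot x}w)=B^{\frac12}\delta^2e^{i\xi_j\cdot x}(q_j\bar\psi-\psi)\,.
$$
As functions of $(t,Y)$, neither $\psi$ nor $w$ depends on the choice of $y_0$, and
neither do $\xi_j$ and $q_j$.
\end{lemma}
\demo
Let $|\xi_j|^2=1+\delta^2(B-B^{1/2}e)$, with $|e-e_0|\le\frac1{10}$. Conjugating
$B^{-1/2}\delta^{-2}H_1$ by $e^{i\xi_j\cdot x}$ gives the symmetric operator
$$
\LL=\LL_0-e+2\xi_{j,1}AB^{-\frac12}D_t+\mathcal P\,,
$$
which does not depend on the choice of $y_0$, where
\begin{multline*}
\mathcal P=\bigl(B^{\frac12}(1-\cos B^{-\frac14}Y)-\tfrac12Y^2\bigr)
-B^{\frac12}\sum_{l\ne j}\epsilon_l\cos\bigl(B^{-\frac14}Y+y_0-(l-j)t\bigr)\\
+AB^{-\frac12}D_t\bigl(2B^{\frac14}k_{j,1}D_Y+A\delta^2D_t\bigr)\,.
\end{multline*}
We have $\mathcal P\mathcal W\subset B^{-1/2}\mathcal F$. Indeed, the first term is
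$O(B^{-1/2})$ on Schwartz space. The second sends $w_0$ to nonzero modes of size
$B^{1/2}$, and sends the rest of $w$ to modes of size $B^2A^{-1}|\log\delta|$. The
third gives modes of size $B^{5/4}\delta$.

Given $f\in\mathcal F$, define $w\in\mathcal W$ by
$$
w_0=(\LL_0-e)^{-1}\bigl(f_0-\langle f_0,\phi_0\rangle\phi_0\bigr)\perp\phi_0\,,\qquad
w_m=\frac{B^{1/2}f_m}{2\xi_{j,1}Am}\,.
$$
Then $\LL w-f+\langle f_0,\phi_0\rangle\phi_0\in B^{-1/2}\mathcal F$. Iterating
finitely many times, we find $w\in\mathcal W$ with $w_0\perp\phi_0$, and a number
$c(f)=\langle f_0,\phi_0\rangle+O(B^{-1/2})$, such that $\LL w=f-c(f)\phi_0$ up to a
negligible error. Both depend linearly on $f$ and continuously on $e$.

Apply this to $f=\mathcal P\phi_0\in B^{-1/2}\mathcal F$, and let $\psi=\phi_0-w$.
Then $\LL\psi=(e_0-e+c(f))\phi_0$ up to a negligible error, and $c(f)=O(B^{-1/2})$.
Pairing with $\psi$ shows that the imaginary part of the coefficient is negligible.
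We choose $e$ so that its real part vanishes. Finally, let
$q_j=c(\psi)/c(\bar\psi)$, and apply the construction to $f=q_j\bar\psi-\psi$.
\findemo

Next we add the reflecting term. With $S(x_1)=\sin(bx_1/B)$, let
$$
V_2=4bS\,\Re\sum_li\epsilon_l'\,\xi_{l,1}\,q_l\,e^{2i\xi_l\cdot x}\,.
$$
Choosing the signs $\epsilon_l'$ at random, we may assume that on $|x|\le h^{-1}$
\begin{equation}\label{V2}
|V_2|+|\nabla V_2|\lesssim Bb\,\delta^{-\frac12}=B\delta^{s+\frac32}\,.
\end{equation}
Let $a(x_1)$ be the function $\exp(B\cos(bx_1/B)-B)$, smoothly cut off to within
distance $B/b$ of one of its maxima. Then $a'=-bSa$, up to a negligible error.
Choose $c_j$ with $c_j^2=\epsilon_j'$, and put
$$
U=c_je^{i\xi_j\cdot x}\psi\,,\qquad u=2\Re(aU)\,.
$$
We multiply $a$ by a constant so that $\|u\|_{L^2}=1$.

\begin{lemma}\label{quasi}
There is $u'$, with $\|u'\|_{H^1}\lesssim b\delta^{-2}$, such that
$(H_1-V_2)(u+u')$ is $O(\eta)$ in $L^2(|x|\le h^{-1})$.
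\end{lemma}
\demo
By Lemma \ref{guide}, $H_1(aU)=2i\xi_{j,1}bSaU+O(bB\delta)$ in $L^2$. Hence
$$
(H_1-V_2)u=-2\Re(f'+f)+O(\eta)\,,
$$
where
\begin{align*}
f'&=2i\xi_{j,1}bSa\,c_je^{i\xi_j\cdot x}(q_j\bar\psi-\psi)\,,\\
f&=2ibSa\sum_l\epsilon_l'\,\xi_{l,1}\,q_l\,e^{2i\xi_l\cdot x}\,(U+1_{l\ne j}\bar U)\,.
\end{align*}
By \eqref{V2}, any function of size $b\delta^{-2}$ is mapped by $V_2$ to one of size
$Bb\delta^{s-1/2}\le\eta$. So it suffices to solve $H_1u_1=f'$ and $H_1u_2=f$, up to
$O(\eta)$, with $u_1$ and $u_2$ of size $b\delta^{-2}$ in $H^1$. For the first
equation we take
$u_1=2i\xi_{j,1}B^{-1/2}\delta^{-2}bSa\,c_je^{i\xi_j\cdot x}w$. The error, which
comes from differentiating $Sa$, is $O(b^2\delta^{-2})$.

For the second, let $\Lambda=A\delta^2\Z\times\delta\Z$, which contains every $k_l$.
Define
$$
\|f\|_*=\Bigl\|\sum_{k\in\Lambda}|\hat f(\cdot+k)|\Bigr\|_{L^2(\R^2/\Lambda)}\gtrsim\|f\|_{L^2}\,,\qquad
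\RR_0=(-\Delta-1-iB^2\delta^2)^{-1}\,.
$$
Put $p(\zeta)=|\zeta|^2-1$. In the region $|\zeta_1|\ge\frac14$, a step of length
$A\delta^2$ in $\zeta_1$ changes $p$ by $\gtrsim A\delta^2$. For a progression of
$O(\delta^{-1})$ such steps, we therefore have
\begin{equation}\label{progression}
\sum\,(|p|+B^2\delta^2)^{-1}\lesssim(B^2\delta^2)^{-1}\,.
\end{equation}
The points $\zeta\pm k_l$ form two such progressions. Thus
$\|\RR_0V_1v\|_*\lesssim B^{-1}\|v\|_*$ whenever $\hat v$ is supported in
$|\zeta_1|\ge\frac13$.

Write frequencies as $\xi_j+(\nu,0)+nk_j$. In the coordinates $(\nu,n)$ the lattice
$\Lambda$ is $A\delta^2\Z\times\Z$. After discarding a negligible part of $SaU$, its
Fourier transform is bounded by a constant times
$$
1_{|n|\le B}\sum_m\alpha_m\,F(\nu-mA\delta^2)\,,\qquad
\alpha_0=1\,,\quad\alpha_m=\frac B{A|m|}\,,
$$
where $F$ is supported in $|\nu|\le\delta^2$ and $\int F^2\,\delta\,d\nu\le1$. Note
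that $\sum\alpha_m\lesssim1$.

Consider the term $e^{2i\xi_l\cdot x}Sa\bar U$, with $d=|l-j|\ge1$. Its frequencies
are $\zeta=2\xi_l-\xi_j-(\nu,0)-nk_j$, and
$$
p(2\xi_l-\xi_j)=2|\xi_l-\xi_j|^2+O(B\delta^2)\approx d^2A^2\delta^2\,.
$$
The shift by $nk_j$ changes $p$ by $O(dAB\delta^2)$. So $|p|\gtrsim d^2A^2\delta^2$
for the terms with $|m|\le cd^2A$, if $c$ is small. For the other terms we use
$\alpha_m\lesssim B(dA)^{-2}$ and \eqref{progression}. Summing over $m$, and over
$O(B)$ values of $n$, gives
$$
\|\RR_0(e^{2i\xi_l\cdot x}Sa\bar U)\|_*\lesssim B\,(dA\delta)^{-2}\,.
$$
For the terms $e^{2i\xi_l\cdot x}SaU$ we have $|p|\approx1$, and the corresponding
bound is $O(B)$. Summing over $l$, we obtain
$\|\RR_0f\|_*\lesssim bB(A\delta)^{-2}$.

All these frequencies satisfy $\zeta_1\ge\frac12$, and multiplication by $V_1$ moves
them by $O(\delta)$. We may thus take $u_2=\sum_{n\le N}(\RR_0V_1)^n\RR_0f$, with $N$
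a large constant. Then $u_2$ has bounded frequencies, and
$\|u_2\|_{L^2}\lesssim bB(A\delta)^{-2}$. Up to a negligible error,
$H_1u_2-f=iB^2\delta^2u_2$, which has norm $O(bB^3A^{-2})=O(\eta)$.
\findemo

Now let $D$ be a Euclidean disc of radius $r<1$, centered at the origin. Consider
any metric on $M$ which on $D$ has the form $\rho\,dx^2$, with
$$
\rho(x)=1+\chi(x)\,(V_1+V_2)(x/h)\,,
$$
where $\chi\in C_c^\infty(D)$ equals $1$ on $\frac34D$. By \eqref{V1}, \eqref{V2}
and the choice of $h$, we have $\|\rho-1\|_{C^s}\lesssim B^{-1}$.

Consider all choices of $j$, of $y_0$, and of the maximum of $a$, for which the
rescaled function $u(x/h)$ is centered in $\frac14D$. With constants depending on
$r$, their number is comparable to
$$
\frac1{A\delta}\cdot\frac\delta h\cdot\frac b{Bh}=h^{-2}bB^{-6}\,.
$$
Cut off each function $(u+u')(x/h)$ to $\frac34D$, by a cutoff equal to $1$ on
$\frac12D$. Since $h\le\eta$, this adds only $O(\eta)$ to the relative error in
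Lemma \ref{quasi}. We obtain functions $v$ on $M$ with
$\|(h^2\Delta_\g+1)v\|\lesssim\eta\|v\|$.

Each $v$ differs, with relative error $o(1)$, from the function $v^0$ obtained by
omitting $u'$ and replacing $\psi$ by the Gaussian $\phi_0$. Distinct functions
$v^0$ have negligible Euclidean inner products. Indeed, different maxima of $a$ give
disjoint supports, and different $y_0$ give Gaussians at distance at least
$2\pi B^{1/4}$ in $Y$. Different $j$ give frequencies concentrated within $B\delta$
of the points $\pm\xi_j$, which are separated by $\gtrsim A\delta$. The normalized
functions $v^0$ thus satisfy Bessel's inequality in $L^2(M)$, up to a constant.

Let $\Pi$ be the spectral projection of $\sqrt{-\Delta_\g}$ onto
$[h^{-1}(1-C\eta),h^{-1}(1+C\eta)]$. For $C$ large,
$\|\Pi v^0\|\ge\frac12\|v^0\|$ for each $v^0$. By Bessel's inequality,
$$
\operatorname{rank}\Pi\gtrsim h^{-2}bB^{-6}=B\,h^{-2}\eta\,.
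$$
The Weyl term increases by only $O(h^{-2}\eta)$ across this interval. So, at or just
outside one of its endpoints, the remainder is at least a constant times
$h^{-2}bB^{-6}=h^{-2+\sigma(s)+O(\eps)}$. The interval has length
$\approx\eta/h\ge1$, so it also meets a unit interval containing $\gtrsim Bh^{-1}$
frequencies.

To finish, start from a smooth metric on $M$ which is flat on an open set, and
choose disjoint discs $D_\nu$ in that set. Carry out the construction in $D_\nu$
with $\eps_\nu\to0$. Take $\delta_\nu$ so small that the perturbation has $C^s$ norm
at most $2^{-\nu}$, and that $B^{1/2}$ exceeds both $\nu$ and all constants
depending on $\eps_\nu$ and $D_\nu$. The resulting metric is of class $C^s$. The
functions $v$ are supported in the individual discs, so the above lower bounds hold
for every $\nu$. This proves Theorem \ref{lower}.\qed

\begin{thebibliography}{99}

\bibitem{Av} V. Avakumovi\'c,
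{\em \"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten},
Math. Z. {\bf 65} (1956), 327--344.

\bibitem{BI} M. Bronstein and V. Ivrii,
{\em Sharp spectral asymptotics for operators with irregular coefficients I. Pushing the limits},
Comm. Partial Differential Equations {\bf 28} (2003), 83--102.

\bibitem{CZ} C. Castro and E. Zuazua,
{\em Concentration and lack of observability of waves in highly heterogeneous media},
Arch. Ration. Mech. Anal. {\bf 164} (2002), 39--72.

\bibitem{CJ} N. Champagnat and P.-E. Jabin,
{\em Well posedness in any dimension for Hamiltonian flows with non BV force terms},
Comm. Partial Differential Equations {\bf 35} (2010), 786--816.

\bibitem{Ch} S.-S. Chern,
{\em An elementary proof of the existence of isothermal parameters on a surface},
Proc. Amer. Math. Soc. {\bf 6} (1955), 771--782.

\bibitem{CNS} J.-C. Cuenin, N. N. Nguyen and X. Su,
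{\em Spectral cluster bounds for orthonormal functions on manifolds with nonsmooth metrics},
arXiv:2505.05904.

\bibitem{DL} R. DiPerna and P.-L. Lions,
{\em Global weak solutions of Vlasov--Maxwell systems},
Comm. Pure Appl. Math. {\bf 42} (1989), 729--757.

\bibitem{GM} F. Golse and J. M\"oller,
{\em Velocity averaging for the Wigner equation with electromagnetic fields},
arXiv:2609.21885.

\bibitem{HS} E. Harrell and J. Stubbe,
{\em On trace identities and universal eigenvalue estimates for some partial differential operators},
Trans. Amer. Math. Soc. {\bf 349} (1997), 1797--1809.

\bibitem{Ho} L. H\"ormander,
{\em The spectral function of an elliptic operator},
Acta Math. {\bf 121} (1968), 193--218.

\bibitem{Iv} V. Ivrii,
{\em Sharp spectral asymptotics for operators with irregular coefficients},
Internat. Math. Res. Notices (2000), no. 22, 1155--1166.

\bibitem{JR} R. Jackiw and C. Rebbi,
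{\em Solitons with fermion number $1/2$},
Phys. Rev. D {\bf 13} (1976), 3398--3409.

\bibitem{KST1} H. Koch, H. Smith and D. Tataru,
{\em Sharp $L^q$ bounds on spectral clusters for H\"older metrics},
Math. Res. Lett. {\bf 14} (2007), 77--85.

\bibitem{KST2} H. Koch, H. Smith and D. Tataru,
{\em Subcritical $L^p$ bounds on spectral clusters for Lipschitz metrics},
Math. Res. Lett. {\bf 15} (2008), 993--1002.

\bibitem{KST3} H. Koch, H. Smith and D. Tataru,
{\em Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics},
Amer. J. Math. {\bf 136} (2014), 1629--1663.

\bibitem{Mi} Y. Miyazaki,
{\em Spectral asymptotics for Dirichlet elliptic operators with non-smooth coefficients},
Osaka J. Math. {\bf 46} (2009), 441--460.

\bibitem{PV} B. Perthame and L. Vega,
{\em Morrey--Campanato estimates for Helmholtz equations},
J. Funct. Anal. {\bf 164} (1999), 340--355.

\bibitem{Pl} \AA. Pleijel,
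{\em On a theorem by P. Malliavin},
Israel J. Math. {\bf 1} (1963), 166--168.

\bibitem{Sm} H. Smith,
{\em Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity metrics},
Math. Res. Lett. {\bf 13} (2006), 967--974.

\bibitem{SmSo} H. Smith and C. Sogge,
{\em On Strichartz and eigenfunction estimates for low regularity metrics},
Math. Res. Lett. {\bf 1} (1994), 729--737.

\bibitem{SmTa} H. Smith and D. Tataru,
{\em Sharp counterexamples for Strichartz estimates for low regularity metrics},
Math. Res. Lett. {\bf 9} (2002), 199--204.

\bibitem{So} C. Sogge,
{\em Concerning the $L^p$ norm of spectral clusters for second order elliptic operators on compact manifolds},
J. Funct. Anal. {\bf 77} (1988), 123--138.

\bibitem{Zi1} L. Zielinski,
{\em Asymptotic distribution of eigenvalues for some elliptic operators with intermediate remainder estimates},
Asymptot. Anal. {\bf 17} (1998), 93--120.

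\bibitem{Zi2} L. Zielinski,
{\em Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients},
Math. Phys. Anal. Geom. {\bf 2} (1999), 291--321; Part 2, Colloq. Math. {\bf 92} (2002), 1--18.

\end{thebibliography}
\end{document}
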